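\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jw}{\langle w\rangle}
\newcommand{\id}{\mathrm{id}}

\title{Links of isolated singularities of Cayley submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Cayley submanifold of $\R^8$ is a 4-dimensional submanifold calibrated by the ${\rm Spin}(7)$-invariant 4-form. Complex surfaces are examples, and the links of their isolated singularities are graph manifolds.

We prove that there is no restriction at all on the link of an isolated Cayley singularity: every closed oriented 3-dimensional submanifold of $S^7$ occurs, up to isotopy. A single union of four planes is the tangent cone of singularities with infinitely many different hyperbolic links.
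\end{abstract}

\section{Introduction}

Let $\omega_0$ and $\Omega_0$ be the standard K\"ahler form and holomorphic volume form of $\R^8=\C^4$. The 4-form $\Phi_0=\frac12\omega_0^2+{\rm Re}\,\Omega_0$ is a calibration, and the submanifolds which it calibrates are called Cayley \cite{HL}. They minimize volume, and they include complex surfaces, special Lagrangian 4-folds and coassociative 4-folds.

By an {\bf isolated Cayley singularity} we mean a properly embedded Cayley submanifold $N$ of a punctured ball about $0\in\R^8$ which meets all small spheres $S^7_r$ transversely and does not extend smoothly over $0$. Its {\bf link} is the oriented submanifold $r^{-1}(N\cap S^7_r)$ of $S^7$. Up to isotopy this is independent of $r$, and $N\cup\{0\}$ is topologically the cone over it. If $N$ is an actual cone, the link is an associative submanifold of the nearly parallel $G_2$-manifold $S^7$.

McLean \cite{McLean} developed the deformation theory of smooth Cayley submanifolds. To compactify their moduli spaces, one has to know which singularities exist. Cayley cones with a symmetry or a ruling were constructed and classified by Fox \cite{Fox} and Lotay \cite{Lotay}. Kawai \cite{Kawai} computed the infinitesimal deformations of homogeneous Cayley cones as a step towards a theory of singular Cayley submanifolds, and such a theory was developed for conical singularities by Moore \cite{Moore} and Englebert \cite{Englebert}. The links in \cite{Kawai} are the 3-torus and spherical space forms. For complex surfaces the possible links are known by the work of Mumford and Grauert: they are the boundaries of negative definite plumbings (see \cite{Mumford,Neumann}), so none is hyperbolic. We solve the corresponding problem for Cayley submanifolds.

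\begin{thm}\label{main1}
Let $M\subset S^7$ be any nonempty closed oriented 3-dimensional submanifold, connected or not. There is an isolated Cayley singularity in flat $\R^8$ whose link is isotopic to $M$. In particular, every closed oriented 3-manifold is the link of an isolated singular point of an area-minimizing integral current in $\R^8$.
\end{thm}

We also control the tangent cone. Write $\R^8=\C\times\C^3$, and set
\begin{align}\label{planes}
e_0=(1,0,0),\qquad e_j=\frac{(0,1,j)}{\sqrt{1+j^2}}\quad(j\ge1),\qquad P_j=\C\times\C e_j .
\end{align}

\begin{thm}\label{main2}
Let $M$ be obtained from $S^3$ by integral surgery on the closure of a pure braid with $n\ge2$ strands. Then $M$ is the link of an isolated Cayley singularity whose unique tangent cone is $P_0+\dots+P_n$, each plane having multiplicity one. In particular, $P_0+P_1+P_2+P_3$ is the tangent cone of infinitely many isolated Cayley singularities whose links are pairwise non-homeomorphic hyperbolic manifolds.
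\end{thm}

To our knowledge, no isolated Cayley singularity with hyperbolic link has appeared in the literature. Our tangent cones are singular along $\C\times\{0\}$, so the singularities are not conical in the sense of \cite{Moore,Englebert}. We do not claim that $M$ is isotopic to an associative submanifold of $S^7$.

Theorem \ref{main1} is a calibrated counterpart of the theorem of Akbulut and King that all knots are links of real algebraic singularities \cite{AK}. Simon \cite{Simon} and Liu \cite{Liu} prescribed very general singular sets of minimal submanifolds by adapting a smooth ambient metric; here the metric and the calibration are the flat ones. The construction closest to ours is due to Sz\'ekelyhidi \cite{Sz}. He obtained minimal hypersurfaces with an isolated singularity and a cylindrical tangent cone by smoothing the slices of the cone at a scale which is a power of the distance to the origin. We borrow this idea. See \cite{MP} for non-isolated singularities with cylindrical tangent cones.

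Our slices are rational curves in $\C^3$, parametrized by $z\in\C\setminus\{0\}$, and their poles trace out the braid. The main point is that a general such curve is infinitesimally rigid once its asymptotic lines are fixed. For this reason the Cayley equation imposes no Cauchy--Riemann equation in $z$. The curves follow their asymptotic lines, and these lines can be translated by arbitrary polynomials in $z$ and $\bar z$.

Section 2 collects facts on the Cayley equation and on topology. In Section 3 we introduce the rational curves and solve the linearized equation on them; one proof is deferred to the appendix. We build an approximate solution in Section 4 and deform it to a Cayley submanifold in Section 5. In Section 6 we identify the links and prove Theorems \ref{main1} and \ref{main2}.

\medskip
{\bf Notation}: For $y=(z,w)\in\C\times\C^3$ we put $r=|y|$, $t=|z|$ and $\jw=(1+|w|^2)^{1/2}$. The real partial derivatives in $z$ are $\partial_1,\partial_2$. A \emph{polynomial} on $\C$ or on $P_j$ means a polynomial in the real coordinates. We fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

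The construction depends on polynomial data and on a large integer $K$. The letter $C$ denotes positive exponents which may change from line to line. They may depend on the data and on exponents fixed earlier, but \emph{never on $K$}. The constants implied by $\lesssim$ and $O(\cdot)$ may depend on $K$ as well. All assertions are made for $r$ or $t$ sufficiently small in terms of these choices.

\section{Preliminaries}

\subsection{The Cayley equation}

By \cite[Theorems IV.1.28 and IV.1.38]{HL}, there is a linear map $\tau:\Lambda^4\R^8\to\R^7$ such that
\begin{align}\label{HLid}
\Phi_0(\xi)^2+|\tau(\xi)|^2=|\xi|^2\qquad\mbox{for every simple 4-vector }\xi,
\end{align}
and the Cayley planes form a 12-dimensional ${\rm Spin}(7)$-orbit $\mathcal C$ in the 16-dimensional Grassmannian of oriented 4-planes. For an oriented 4-plane $P$ with unit 4-vector $\xi_P$, set
\[
\tau_P(B)=\tau((\id+B)_*\xi_P),\qquad B\in{\rm Hom}(P,\R^8).
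\]
This is a polynomial in $B$, and we write $\tau'_P$ for its linear part. We denote by $\times$ the complex bilinear cross product of $\C^3$.

\begin{lem}\label{lin}
Let $e\in\C^3$ be a unit vector and let $P=\{(z,xe);\ z,x\in\C\}$. There is a real linear isometry $I_P$ from $P^\perp\subset\C^3$ onto the image of $\tau'_P$, depending smoothly on $P$, such that for every real linear map $v:P\to\C^3$
\[
\tau'_P(dv)=2I_P\left((\partial_{\bar z}v)^\perp+\overline{e\times\partial_{\bar x}v}\right).
\]
\end{lem}

\begin{proof}
Both sides vanish if $v$ is tangent to $P$. Using ${\rm SU}(3)$ and (\ref{HLid}), it suffices to compare norms when $e=(1,0,0)$ and $v=(0,v_2,v_3)$. For $\xi=(\id+dv)_*\xi_P$ we have, up to terms of order at least three,
\begin{gather*}
|\xi|=1+|\partial v|^2+|\bar\partial v|^2,\qquad
\tfrac12\omega_0^2(\xi)=1+|\partial v|^2-|\bar\partial v|^2,\\
{\rm Re}\,\Omega_0(\xi)=4\,{\rm Re}(v_{2,\bar z}v_{3,\bar x}-v_{2,\bar x}v_{3,\bar z}),
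\end{gather*}
where $|\partial v|^2=|v_z|^2+|v_x|^2$ and $|\bar\partial v|^2=|v_{\bar z}|^2+|v_{\bar x}|^2$. Hence (\ref{HLid}) gives
\[
|\tau'_P(dv)|^2=4|v_{2,\bar z}-\overline{v_{3,\bar x}}|^2+4|v_{3,\bar z}+\overline{v_{2,\bar x}}|^2 .
\]
The lemma follows with $I_P(\eta)=\tau'_P(\eta\otimes d\,{\rm Re}\,z)$.
\end{proof}

Since $|\tau|$ is ${\rm Spin}(7)$-invariant on simple 4-vectors, $E_P={\rm Im}\,\tau'_P$ has dimension 4 for every $P\in\mathcal C$. Counting dimensions, the kernel of $\tau'_P$ in ${\rm Hom}(P,P^\perp)$ is $T_P\mathcal C$. Extend $P\mapsto E_P\subset\R^7$ smoothly to a neighborhood of $\mathcal C$, let $\pi_P$ be the orthogonal projection onto $E_P$, and set
\[
F_P=\pi_P\circ\tau_P,\qquad L_P=\pi_P\circ\tau'_P .
\]

\begin{lem}\label{small}
If $P$ is close enough to $\mathcal C$, $B$ is small enough and $F_P(B)=0$, then $(\id+B)P$ is Cayley.
\end{lem}

\begin{proof}
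Write $(\id+B)P$ as the graph of a small $B_0\perp T_Q\mathcal C$ over a nearby $Q\in\mathcal C$. Then $\tau_Q(B_0)=\tau_Q'(B_0)+O(|B_0|^2)$ and $|\tau'_Q(B_0)|\gtrsim|B_0|$. Since $\pi_P$ is close to the identity on $E_Q$, the equation $\pi_P\tau_Q(B_0)=0$ forces $B_0=0$.
\end{proof}

For an oriented submanifold $X$ whose tangent planes are close to $\mathcal C$ and a map $v:X\to\R^8$, we write $F(v)=F_{TX}(dv)$ and $Lv=L_{TX}(dv)$. These are sections of $E=E_{TX}$, which we regard as $\R^7$-valued functions. We do not require $v$ to be normal.

\begin{lem}\label{product}
Let $\Sigma\subset\C^3$ be a smooth complex curve with holomorphic parametrization $\gamma(\zeta)$. For a normal vector field $v$ on $\C\times\Sigma$ we have $Lv=I(Dv)$, where
\[
D=\partial_1+i\partial_2+A,\qquad Av=2|\gamma'|^{-2}\,\overline{\partial_{\bar\zeta}(\gamma'\times v)} .
\]
The operator $A$ is formally self-adjoint and of Dirac type on $\Sigma$, and $DD^*=\Delta_++A^2$, where $\Delta_+=-\partial_1^2-\partial_2^2$.
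\end{lem}

\begin{proof}
The formula is Lemma \ref{lin} with $e=\gamma'/|\gamma'|$. The symbol of $A$ at a unit covector is an isometry. For compactly supported normal fields on $\Sigma$, the real $L^2$ product of $Av$ and $u$ is $2\,{\rm Re}\int\det(\gamma',v_{\bar\zeta},u)\,d^2\zeta$. This is symmetric in $u$ and $v$ by integration by parts. Finally $D^*=-\partial_1+i\partial_2+A$ and $Ai=-iA$.
\end{proof}

\begin{lem}\label{extend}
Let $P$ be as in Lemma \ref{lin}. Every polynomial $u^0:\C\to P^\perp$ extends to a polynomial $u:P\to P^\perp$ with $L_P(du)=0$, $u(z,0)=u^0(z)$, and the same order of vanishing at the origin.
\end{lem}

\begin{proof}
Put $s={\rm Re}\,x$. For functions of $(z,s)$, Lemma \ref{lin} turns the equation into $\partial_su=Tu$, where $T$ is a combination of $\partial_1,\partial_2$ with constant matrix coefficients. Take the finite sum $u=\sum_k s^kT^ku^0/k!$.
\end{proof}

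\subsection{Topological facts}

\begin{prop}[{\cite{Lickorish}, see \cite[Section 2]{Etnyre}}]\label{Lick}
Every closed connected oriented 3-manifold is obtained from $S^3$ by surgery with coefficients $\pm1$ on the closure of a pure braid.
\end{prop}

A split strand with coefficient 1 does not change the manifold, so we may assume that there are at least two strands.

\begin{prop}[\cite{Haefliger}]\label{Haef}
Two embeddings of a closed oriented 3-manifold $M$ in $S^7$ are isotopic if the pairwise linking numbers of their components agree.
\end{prop}

\begin{proof}
By Haefliger's theorem, two embeddings of a closed $k$-manifold $M$ in $\R^m$ with $2m>3(k+1)$ are isotopic if their Gauss maps $M\times M\setminus{\rm diagonal}\to S^{m-1}$ are $\Z_2$-equivariantly homotopic. This applies to $(k,m)=(3,7)$. The quotient of the domain by $\Z_2$ is a 6-manifold. Its noncompact components are homotopy equivalent to 5-complexes and carry no obstruction. Its compact components are the products of two different components of $M$. On these the Gauss map is classified by its degree, which is the linking number.
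\end{proof}

The next lemma allows us to work with polynomials. It is in the spirit of \cite{AK}. Breaking the symmetry $z\mapsto-z$ by an odd term of higher order is also used in \cite{Bode}.

\begin{lem}\label{loops}
Let $W\ne0$ be a homogeneous holomorphic polynomial on $\C^k$. For every free homotopy class of loops in $\{W\neq0\}$ there is a polynomial $p:\C\to\C^k$ such that $W(p(z))\ne0$ for $0<|z|<1$ and the loops $\theta\mapsto p(te^{i\theta})$, $0<t<1$, lie in this class.
\end{lem}

\begin{proof}
Extend a loop in the class to a generic smooth map $q$ from the closed disc of radius 2 to $\C^k$. It meets $\{W=0\}$ only in its regular part, transversely, at a finite set $Z$ of parameters. After a diffeomorphism of the disc fixing its boundary, $Z\subset S^1\setminus\{-1\}$. Replace $q$ by a $C^1$-close polynomial with the same values on $Z$. This changes neither $Z$ nor the class of the boundary loop. Put
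\[
\sigma(z)=(1+{\rm Re}\,z)\,z^2/|z|^2,\qquad p(z)=|z|^{2\deg q}\,q(\sigma(z)).
\]
Then $p$ is a polynomial. If $0<|z|<1$ and $|\sigma(z)|=1$, then ${\rm Re}\,z=0$ and $\sigma(z)=-1$. Hence $\sigma$ misses $Z$, and $W(p(z))\neq0$.

The loop $\sigma(te^{i\theta})=(1+t\cos\theta)e^{2i\theta}$ is the product of two loops based at $-1$. The first runs once around the outside of the unit circle, and the second stays inside. In the complement of $Z$ the first is homotopic to the boundary circle and the second is contractible.
\end{proof}

\section{Families of rational curves in $\C^3$}

Fix $n\ge2$. We call the vectors in $\{0\}\times\C^2\subset\C^3$ \emph{vertical}, and put $[u,u']=\det(e_0,u,u')$. For distinct $p_1,\dots,p_n\in\C$, define an $n\times n$ matrix $G(p)$ by
\[
G_{jj}=0,\qquad G_{jk}=\frac{[e_j,e_k]}{p_j-p_k}\quad(j\ne k).
\]
If $p_j=j$ for all $j$, then after rescaling rows and columns all entries off the diagonal are $-1$, and the determinant is $1-n$. Thus
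\begin{align}\label{detG}
\det G\not\equiv0 .
\end{align}

\begin{definition}
Polynomials $p_j,\lambda_j:\C\to\C$ $(1\le j\le n)$ and $b:\C\to\C^3$ are {\bf admissible data} if
\begin{enumerate}
\item for small $z\neq0$ the $p_j(z)$ are distinct, $\lambda_j(z)\ne0$ and $\det G(p(z))\ne0$;
\item $\lambda_k/(p_j-p_k)$ is a polynomial whenever $j\neq k$.
\end{enumerate}
\end{definition}

Fix admissible data. By the {\L}ojasiewicz inequality \cite[Section 2.6]{BCR}, $|p_j-p_k|^{-1}$, $|\lambda_j|^{-1}$ and $|G^{-1}|$ are $\lesssim t^{-C}$. For small $z\ne0$, let $\Sigma_z\subset\C^3$ be the image of
\[
\gamma_z(\zeta)=b(z)+\zeta e_0+\sum_{j=1}^n\frac{\lambda_j(z)}{\zeta-p_j(z)}\,e_j .
\]
It is a graph over the punctured line $\C e_0$, so it is smooth and properly embedded. Its asymptotic lines are $c_j(z)+\C e_j$, where $c_j$ is the component orthogonal to $e_j$ of
\[
b\quad(j=0),\qquad b+p_je_0+\sum_{k\ne j}\frac{\lambda_k}{p_j-p_k}\,e_k\quad(j\ge1).
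\]
Each $c_j$ is a polynomial.

We use the following local H\"older norms. Let $X$ be a submanifold of Euclidean space with a positive 2-Lipschitz scale function $\rho$. For a vector-valued function $f$ on $X$ and $y\in X$, set
\[
|f|_y=\sup_{y'}|f(y')|+\rho(y)^{1/2}\sup_{y'\neq y''}\frac{|f(y')-f(y'')|}{|y'-y''|^{1/2}} .
\]
Here $y',y''$ range over the points of $X$ within Euclidean distance $\kappa\rho(y)$ of $y$, and $\kappa>0$ is a constant much smaller than the angles between the lines $\C e_j$. We extend differentials by zero on normal vectors, so that $|df|_y$ is defined. On $\Sigma_z$ and on $X_z=\C\times\Sigma_z$ we take $\rho=\jw$ and put $\|f\|=\sup_y|f|_y$. The first coordinate of $X_z$ is denoted by $z'$.

This section has three results, which we state before turning to the proofs.

\begin{lem}\label{geom}
There is $a_0>0$ for which the following hold.
\begin{enumerate}
\item The curve $\Sigma_z$ has $n+1$ disjoint ends $\{xe_j+c_j(z)+h_j(z,x);\ |x|>t^{-a_0}\}$, and the rest of $\Sigma_z$ lies in $\{|w|\le2t^{-a_0}\}$. Here $h_j\perp\C e_j$ is holomorphic in $x$, and $|\nabla_z^k\partial_x^lh_j|\lesssim t^{-C}|x|^{-1-l}$ for $k+l\le3$.
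\item Let $a>0$. Where $|\gamma_z(\zeta)|\le t^{-a}$, the quantities $|\zeta|$, $|\zeta-p_j|^{-1}$ and the derivatives of $\gamma$ in $(z,\zeta)$ up to any given order are $\lesssim t^{-C}$.
\item For some $C$ and all $w\in\Sigma_z$, the part of $\Sigma_z$ within distance $t^C\jw$ of $w$ is a single graph over $T_w\Sigma_z$ with gradient at most $1/10$.
\end{enumerate}
\end{lem}

\begin{prop}\label{inv2}
Let $a>a_0$. For every normal field $f$ on $\Sigma_z$ with $\|f\|<\infty$ and support in $\{|w|\le t^{-a}\}$, there is a normal field $v$, depending linearly on $f$, such that
\[
Av=f,\qquad \jw|v|_w+\jw^2|dv|_w\lesssim t^{-C}\|f\| .
\]
\end{prop}

\begin{prop}\label{inv4}
Let $a>a_0$. There is an exponent $C_1$ with the following property. Let $m>a$ and $\ell=t^{-m}$. For every normal field $f$ on $X_z$ with $\|f\|<\infty$ and support in $\{|z'|\le1,\ |w|\le t^{-a}\}$, there are normal fields $v,g_1,g_2$, depending linearly on $f$, such that $Dv=f+g_1+g_2$ and
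\begin{enumerate}
\item $g_1$ is supported in $\{|z'|,|w|\le2\ell\}$, and $|g_1|_y\lesssim t^{-C_1}\ell^{-3}\jw^{-1}\|f\|$;
\item $g_2$ is supported in $\{|z'|,|w|\le2\ell^3\}$, and $|g_2|_y\lesssim t^{-C_1}\ell^{-11}\|f\|$;
\item $v$ is supported in $\{|z'|,|w|\le2\ell^3\}$, and $\|v\|+\|dv\|\lesssim t^{-C}\|f\|$.
\end{enumerate}
The exponent $C$ depends on $m$, but $C_1$ does not.
\end{prop}

\begin{rem}
The invertibility of $G$ says that $\Sigma_z$ has no nonzero holomorphic normal field tending to zero at infinity. For the projective closure, with normal bundle $\mathcal N$, this is the condition $H^0(\mathcal N(-2))=0$ studied in \cite{EH}. It fails for conics, that is, for $n=1$.
\end{rem}

\begin{proof}[Proof of Lemma \ref{geom}]
Let $j\ge1$ and $s=\zeta-p_j$. On a disc $|s|<t^C$ we have $\gamma_z=\lambda_je_j/s+\phi_j(z,s)$, where $\phi_j$ is holomorphic in $s$ and its derivatives up to any given order are $\lesssim t^{-C}$. The coordinate $x=\langle\gamma_z,e_j\rangle$ satisfies
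\begin{align}\label{xs}
\frac1x=\frac{s}{\lambda_j+s\langle\phi_j,e_j\rangle}.
\end{align}
By the inverse function theorem, on a disc $|1/x|<t^C$ the variable $s$ is a holomorphic function of $1/x$, with derivatives in $(z,1/x)$ bounded by $t^{-C}$. The same is then true of $h_j$, which is the component of $\phi_j(z,s)-\phi_j(z,0)$ orthogonal to $e_j$. As $h_j$ vanishes at $1/x=0$, the estimate in 1 follows. For $j=0$ we have $x=\zeta+\langle b,e_0\rangle$, and the estimate is immediate. Outside these neighborhoods of the poles we have $|\gamma_z|\lesssim t^{-C}$, so 1 holds for large $a_0$.

Near $p_j$ we have $|\gamma_z|\ge|\lambda_j|/|s|-t^{-C}$, and everywhere $|\gamma_z|\geq|\zeta|-|b|$. This gives 2. Assertion 3 follows from 1 where $|w|\geq t^{-a}$ for a sufficiently large $a$. Elsewhere it follows from 2 and the inequality $|\gamma_z(\zeta)-\gamma_z(\zeta')|\ge|\zeta-\zeta'|$.
\end{proof}

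\begin{proof}[Proof of Proposition \ref{inv2}]
Assume $\|f\|=1$ and write $\gamma=\gamma_z$. We look for $v$ as the normal part of a vertical field $V(\zeta)$. Then $Av=2|\gamma'|^{-2}\overline{\gamma'\times V_{\bar\zeta}}$. Since $\gamma'-e_0$ is vertical, $|\gamma'\times V|\ge|V|$ for vertical $V$. Thus $V\mapsto\overline{\gamma'\times V}$ is a bijection from the vertical vectors to the normal vectors, and the equation becomes $V_{\bar\zeta}=\psi$ for a vertical field $\psi$ determined by $f$.

By Lemma \ref{geom}, $\psi$ is supported in $\{|\zeta|\le t^{-C}\}$, vanishes on the discs $|\zeta-p_j|<t^C$, and has $C^{1/2}$ norm $\lesssim t^{-C}$. Its Cauchy transform $V_0=(\pi\zeta)^{-1}*\psi$ therefore has $C^{1,1/2}$ norm $\lesssim t^{-C}$. Set
\[
V=V_0+\sum_{k=1}^n\frac{\mu_k}{\zeta-p_k}\,e_k,\qquad\mbox{where}\quad\sum_kG_{jk}\mu_k=-[e_j,V_0(p_j)] .
\]
Then $|\mu_k|\lesssim t^{-C}$, and the constant term of the Laurent series of $V$ at $p_j$ is a multiple $\mu_j'e_j$ of $e_j$. Hence, with $s=\zeta-p_j$, the field
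\[
V+\lambda_j^{-1}(\mu_js+\mu'_js^2)\,\gamma'
\]
is holomorphic on a disc $|s|<t^C$, is $\lesssim t^{-C}$ there, and vanishes at $s=0$. Its normal part is still $v$. Near $\zeta=\infty$, $V$ itself is holomorphic and tends to zero. So on each end, for $|x|>t^{-C}$, $v$ is the normal part of a holomorphic function of $1/x$ which is $\lesssim t^{-C}$ and vanishes at $1/x=0$. The Cauchy estimates give the required bound there. On the rest of $\Sigma_z$ it follows from Lemma \ref{geom}.
\end{proof}

Proposition \ref{inv4} is deduced from Proposition \ref{inv2} in the appendix.

\section{Approximate Cayley submanifolds}

Let $K$ be a large multiple of 4. We shrink $\Sigma_z$ by the factor $\eps$ and use the scale function $\rho$ on $\R^8\setminus\{0\}$, where
\[
\eps=\eps(z)=|z|^K,\qquad\rho=(\eps^2+|w|^2)^{1/2}.
\]
Note that $r^K\lesssim\rho\le r$. Let $(z,x)$ be the coordinates of the point $(z,xe_j)\in P_j$. By Lemma \ref{extend}, there are polynomials $u_j:P_j\to P_j^\perp$, vanishing to order at least $K$ at the origin, with
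\[
L_{P_j}(du_j)=0,\qquad u_j(z,0)=\eps c_j(z).
\]
The $j$-th end of $\eps\Sigma_z$ is the graph of $u_j(z,0)+\hat h_j(z,x)$, where $\hat h_j=\eps h_j(z,x/\eps)$ satisfies
\begin{align}\label{hhat}
|\nabla_z^k\partial_x^l\hat h_j|\lesssim t^{-C}\eps^2|x|^{-1-l}\qquad(k+l\le3).
\end{align}
Fix $a_1\ge a_0+1$ such that $2a_1\ge C+1$ for the exponent in (\ref{hhat}), and put $R=R(z)=t^{K-a_1}$. On $\{|x|>R/2\}\subset P_j$ define
\[
U_j=u_j(z,0)+\bigl(1-\chi(|x|/R)\bigr)\bigl(u_j(z,x)-u_j(z,0)\bigr)+\chi(|x|/t)\,\hat h_j(z,x).
\]
We have $U_j=u_j$ for $|x|\ge2t$, and this defines $U_j$ at $z=0$. For $|x|\le R$, the graph of $U_j$ lies in the family $\{(z,w);\ z\ne0,\ w\in\eps\Sigma_z\}$. The {\bf core} is this family with the parts $|x|>R$ of its ends removed. Let $N_0$ be the union of the core and the graphs of $U_0,\dots,U_n$, in a small punctured ball. We orient $N_0$ by the complex coordinates $(z,\zeta)$ on the core and $(z,x)$ on the graphs.

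\begin{prop}\label{approx}
For large $K$, $N_0$ is a properly embedded smooth submanifold of the punctured ball with the following properties.
\begin{enumerate}
\item $|\nabla^kU_j|\lesssim r|x|^{1-k}$ for $0\le k\le3$.
\item Let $m'>0$ be fixed before $K$. Let $z_*\neq0$, $t_*=|z_*|$ and $\eps_*=\eps(z_*)$. The part of $\eps_*^{-1}(N_0-(z_*,0))$ in $\{|z'|,|w|\le t_*^{-m'}\}$ is the image of a domain in $X_{z_*}$ under an embedding $\Psi$ which preserves $z'$ and satisfies $\|\Psi-\id\|_{C^3}\lesssim t_*^{K-C}$.
\item For some $C$ and all $y\in N_0$, the part of $N_0$ within distance $r^C\rho$ of $y$ is a single graph over $T_yN_0$ with gradient at most $1/2$. The local norms $|\cdot|_y$ of the Gauss map are $\lesssim r^{-C}$. As $r\to0$, $T_yN_0$ approaches $\mathcal C$, and the normal part of the position vector $y$ is $o(r)$.
\item $|F(0)|_y\lesssim r^{2K-C}\rho^{-1}$.
\end{enumerate}
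\end{prop}

\begin{proof}
The $k$-th derivatives of both cutoff functions are $\lesssim|x|^{-k}$. We have $|u_j(z,0)|\lesssim\eps\lesssim t|x|$, $|u_j(z,x)-u_j(z,0)|\lesssim r^{K-1}|x|$ and $|\nabla^ku_j|\lesssim r^{K-k}$. Together with (\ref{hhat}) and the choice of $a_1$, this proves 1. In particular the graphs are mutually disjoint, and $N_0$ is embedded.

For 2, put $z=z_*+\eps_*z'$. In the region considered, $|z-z_*|$ and $|x|$ are $\lesssim t_*^{K-m'}$, so $\chi(|x|/t)=1$. Define
\[
\Psi(z',\gamma_{z_*}(\zeta))=\Bigl(z',\ \frac{\eps}{\eps_*}\gamma_z(\zeta)+\frac{1-\chi(|x|/R)}{\eps_*}\bigl(u_j(z,x)-u_j(z,0)\bigr)\Bigr),
\]
where the last term is present only on the $j$-th end and $x=\langle\eps\gamma_z(\zeta),e_j\rangle$. This term and $\eps/\eps_*-1$ are $O(t_*^{K-C})$ in $C^3$. So is $\gamma_z-\gamma_{z_*}$, by part 2 of Lemma \ref{geom}. This proves 2. Assertion 3 follows from 1 on the graphs, and from 2 and Lemma \ref{geom} near the core.

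We prove 4. Where $|w|\le4R$, assertion 2 gives $|F(0)|_y\lesssim t^{K-C}$, because $X_{z_*}$ is complex. This suffices, since $\rho\lesssim t^{K-a_1}$ there. Where $|x|\ge2R$, write
\[
dU_j=du_j+B'+B'',\qquad B'=\chi(|x|/t)\,\partial_x\hat h_j\,dx .
\]
The terms $B'$ and $B''$ vanish unless $r\lesssim t$, and by (\ref{hhat})
\[
|B'|_y\lesssim t^{-C}\eps^2|x|^{-2},\qquad|B''|_y\lesssim t^{-C}\eps^2|x|^{-1}.
\]
Since $B'$ is complex linear, $\tau_{P_j}(B')=0$. Since also $\tau'_{P_j}(du_j)=0$, we obtain
\[
|\tau_{P_j}(dU_j)|_y\lesssim|du_j|_y^2+|du_j|_y|B'|_y+|B''|_y\lesssim r^{2K-C}|x|^{-1},
\]
where we used $|du_j|_y\lesssim r^{K-1}$ and $\eps\le|x|$. Here $|x|$ is comparable to $\rho$.
\end{proof}

\section{Deformation to a Cayley submanifold}

Let $\beta=7K/4$, which is an integer, and let $\delta>0$ be small. Denote by $\mathcal B$ the Banach space of sections $f$ of $E\to N_0$ which vanish for $r\ge2\delta$ and have finite norm
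\[
\|f\|_{\mathcal B}=\sup_y\ r^{-\beta}\rho^{3/2}|f|_y .
\]
The first statement below provides an approximate right inverse of $L$, and the second solves the Cayley equation.

\begin{prop}\label{param}
For large $K$ there is a linear operator $\mathcal P$ from $\mathcal B$ to $\R^8$-valued functions on $N_0$ such that, for $r\le3\delta$ and with constants independent of $\delta$,
\begin{align}
\rho^{-1}|\mathcal Pf|+|d\mathcal Pf|_y&\lesssim r^{\beta-C}\rho^{-3/2}\|f\|_{\mathcal B},\label{P1}\\
|L\mathcal Pf-f|_y&\lesssim r^{\beta+1}\rho^{-3/2}\|f\|_{\mathcal B}.\label{P2}
\end{align}
\end{prop}

\begin{prop}\label{solve}
For large $K$ and small $\delta$, there is a map $v:N_0\cap\{r<\delta\}\to\R^8$ with
\begin{align}\label{vest}
\rho^{-1}|v|+|dv|\lesssim r^{K/4-C}
\end{align}
such that $\id+v$ is an embedding whose image $N$ is, near $0$, an isolated Cayley singularity. It defines an area-minimizing integral current without boundary near $0$, whose unique tangent cone is $P_0+\dots+P_n$.
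\end{prop}

\begin{proof}[Proof of Proposition \ref{param}]
Assume $\|f\|_{\mathcal B}=1$. Put $R_1=t^{-2}R$, and write $f=f^{\rm in}+f^{\rm out}$ with $f^{\rm in}=\chi(|w|/R_1)f$. Both terms have bounded norm. We treat them separately and set $\mathcal Pf=v^{\rm in}+v^{\rm out}$.

\medskip
\emph{The outer part.} Regard $f_j=\pi_{P_j}f^{\rm out}$, restricted to the graph of $U_j$, as a function on $P_j$. It is supported in $\{|x|\ge R_1/2\}$, and $|f_j|\lesssim r^\beta|x|^{-3/2}$. By Lemma \ref{product}, $L_{P_j}\circ d$ is a Dirac operator with constant coefficients on $P_j\cong\R^4$. Let $\Gamma$ be its fundamental solution, homogeneous of degree $-3$. For $y=(z,x)$ and $y'=(z',x')$ in $P_j$, let $\Gamma_\beta(y,y')$ be the Taylor polynomial of degree $\beta-1$ of $y\mapsto\Gamma(y-y')$ at $0$. It is annihilated by the operator. Hence
\[
v_j(y)=\int_{P_j}\bigl(\Gamma(y-y')-\Gamma_\beta(y,y')\bigr)f_j(y')\,dy'
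\]
solves $L_{P_j}(dv_j)=f_j$. We claim that the integral converges and that
\begin{align}\label{flat}
|v_j|\lesssim r^\beta(|x|+R_1)^{-1/2}.
\end{align}

The function $|x'|^{-3/2}$ is integrable over the unit sphere. For $|y'|\ge2r$ the kernel is $\lesssim r^\beta|y'|^{-3-\beta}$, so this region contributes $O(r^{\beta-1/2})$. For $|y'|\le2r$ the Taylor term of degree $k\le\beta-1$ contributes $O(r^k\int_0^{2r}s^{\beta-k-3/2}ds)=O(r^{\beta-1/2})$. It remains to estimate the contribution of $\Gamma(y-y')$ for $|y'|\le 2r$. Integrating first in $z'$, we bound it by
\begin{align}\label{conv}
r^\beta\int_{\C}|x-x'|^{-1}|x'|^{-3/2}\,d^2x'\lesssim r^\beta|x|^{-1/2}.
\end{align}
This proves (\ref{flat}) for $|x|\ge R_1$. If $|x|<R_1$, then $r\lesssim t$. The points with $|z'|\le t/2$ have $|y-y'|\gtrsim r$ and contribute $O(r^{\beta-1/2})$. The other points of the support have $|x'|\gtrsim R_1(z)$, and the integral in (\ref{conv}) over this range is $\lesssim R_1^{-1/2}$. This proves (\ref{flat}).

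Schauder estimates on balls of radius comparable to $|x|$ now give $|dv_j|_y\lesssim r^\beta|x|^{-3/2}$. Near $\{R\le|x|\le2R\}$ we have $f_j=0$, so there (\ref{flat}) gives the better bound
\begin{align}\label{better}
R^{-1}|v_j|_y\lesssim r^\beta R^{-1}R_1^{-1/2}=t\,r^{\beta}R^{-3/2}.
\end{align}
Let $v^{\rm out}$ be $(1-\chi(|x|/R))v_j$ on the graph of $U_j$, and zero on the core. It satisfies (\ref{P1}). The difference $Lv^{\rm out}-f^{\rm out}$ consists of the derivative of the cutoff, the difference between the coefficients of $L$ and $L_{P_j}$, and the term $(\pi_{P_j}-\pi_{TN_0})f^{\rm out}$. The first obeys (\ref{P2}) by (\ref{better}). The other two obey it because $|dU_j|_y\lesssim r$.

\medskip
\emph{The inner part.} Since $|\nabla\eps|\to0$ as $z\to0$, we can choose points $z_k$ in the punctured disc such that, with $t_k=|z_k|$ and $\eps_k=\eps(z_k)$, the discs of radius $\eps_k/2$ about them cover it and the discs of radius $\eps_k/20$ are disjoint. Take a partition of unity $\{\psi_k\}$ subordinate to the discs of radius $\eps_k$, with $|\nabla\psi_k|\lesssim\eps_k^{-1}$.

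Let $a=a_1+3$, and let $m>a$ be an exponent to be chosen. Let $\Psi_k$ be the map in part 2 of Proposition \ref{approx} for $z_*=z_k$ and $m'=3m+1$, and put $\Xi_k=(z_k,0)+\eps_k\Psi_k$. It maps a domain in $X_{z_k}$ into $N_0$, and $\rho\circ\Xi_k$ is comparable to $\eps_k\jw$. By part 3 of Lemma \ref{geom}, $\Psi_k$ changes Euclidean distances by factors close to 1, so the local norms correspond. The normal field
\[
\tilde f_k=I^{-1}\pi_{TX_{z_k}}\bigl((\psi_kf^{\rm in})\circ\Xi_k\bigr)
\]
is supported in $\{|z'|\le1,\ |w|\le t_k^{-a}\}$. It satisfies $\|\tilde f_k\|\lesssim t_k^{\beta-C}\eps_k^{-3/2}$ with $C$ independent of $m$. Apply Proposition \ref{inv4} to obtain $\tilde v_k,g_{1,k},g_{2,k}$, and set
\[
v_k=\eps_k\,\tilde v_k\circ\Xi_k^{-1},\qquad v^{\rm in}=\sum_kv_k .
\]
The coefficients of $L$ depend only on the tangent plane. Thus Lemma \ref{product} and the estimate for $\Psi_k-\id$ give, in the local norms,
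\begin{align}\label{patch}
Lv_k-\psi_kf^{\rm in}=\bigl(I(g_{1,k}+g_{2,k})\bigr)\circ\Xi_k^{-1}+O\bigl(t_k^{K-C}\,t_k^\beta\eps_k^{-3/2}\bigr).
\end{align}

Fix $y\in N_0$. If the index $k$ contributes to a local norm at $y$, then $|z-z_k|+|w|\lesssim t_k^{K-3m}$. So $t_k$, $t$ and $r$ are comparable, and so are $\eps_k$ and $\eps$. Put $\ell=t^{-m}$. There are $O(\ell^2)$ contributing terms $g_{1,k}$, and there are none unless $\rho/\eps\lesssim\ell$. There are $O(\ell^6)$ contributing terms of the other kinds, and none unless $\rho/\eps\lesssim\ell^3$. Summing (\ref{patch}), we obtain
\begin{align*}
r^{-\beta}\rho^{3/2}|Lv^{\rm in}-f^{\rm in}|_y
&\lesssim t^{-C_2}\bigl(\ell^2\ell^{-3}\ell^{1/2}+\ell^6\ell^{-11}\ell^{9/2}\bigr)+t^{K-C}\\
&\lesssim t^{m/2-C_2}+t^{K-C},
\end{align*}
where $C_2$ is independent of $m$ and $K$. Choose $m\ge2C_2+2$, and then $K\geq C+1$. This gives (\ref{P2}). The same count and part 3 of Proposition \ref{inv4} give (\ref{P1}).
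\end{proof}

\begin{proof}[Proof of Proposition \ref{solve}]
Write $F(v)=F(0)+Lv+Q(dv)$. Here $Q$ is a polynomial without constant or linear term, and its coefficients have local norms $\lesssim r^{-C}$. On the closed unit ball of $\mathcal B$ consider
\[
\mathcal Tf=-\chi(r/\delta)\bigl(F(0)+(L\mathcal Pf-f)+Q(d\mathcal Pf)\bigr).
\]
By part 4 of Proposition \ref{approx}, $\|\mathcal T0\|_{\mathcal B}\lesssim\delta^{K/4-C}$. Since $\rho\gtrsim r^K$, we have $r^{\beta}\rho^{-3/2}\lesssim r^{K/4}$. Hence (\ref{P1}) gives $|d\mathcal Pf|_y\lesssim r^{K/4-C}$, and (\ref{P1}) and (\ref{P2}) imply
\[
\|\mathcal Tf-\mathcal Tf'\|_{\mathcal B}\lesssim(\delta+\delta^{K/4-C})\|f-f'\|_{\mathcal B}.
\]
No exponent $C$ depends on $K$. So for large $K$, and then small $\delta$, $\mathcal T$ is a contraction of the unit ball. If $f$ is its fixed point, then $v=\mathcal Pf$ satisfies (\ref{vest}), and $F(v)=0$ for $r<\delta$.

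Suppose that $y+v(y)=y'+v(y')$. By (\ref{vest}), for large $K$ both points lie in one of the graphs in part 3 of Proposition \ref{approx}. Since $dv$ is small, $y=y'$. As $|v|=o(r)$, the image $N$ is a properly embedded $C^{1,1/2}$ submanifold of a punctured ball. It is Cayley by Lemma \ref{small}, hence minimal, and hence real analytic \cite{Morrey}. The normal part of the position vector on $N$ is $o(r)$, so $N$ is transverse to small spheres.

The image of the core has volume $O(r^{2K-C})$ in the ball of radius $r$. The rest of $N$ consists of graphs over the $P_j$ whose gradients tend to zero at the origin. Thus the rescalings of $N$ converge to $P_0+\dots+P_n$, and $0$ is a singular point. The volume of $N$ in the ball of radius $r$ is $O(r^4)$, so a radial cutoff shows that the current has no boundary at $0$. Being calibrated, it minimizes area.
\end{proof}

\section{Computation of the links}

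\subsection{The case of a connected link}

\begin{prop}\label{link}
The link of $N$ is orientation-preservingly diffeomorphic to the result of surgery on the closure of the pure braid $\theta\mapsto(p_1,\dots,p_n)(te^{i\theta})$. The coefficient of the $j$-th strand is the winding number of $\lambda_j$ around $z=0$.
\end{prop}

\begin{proof}
Define a continuous function $\mu$ on $N_0$ by $\mu=t$ on the core and $\mu=\max(t,|x|)$ on the graphs. The tangential part of the position vector on $N_0$ is $y+o(r)$. Both $\mu$ and, by (\ref{vest}), $|y+v(y)|$ are comparable to $r$ and increase strictly along its flow. So each flow line meets each small level set of either function exactly once, and the link is homeomorphic to $\{\mu=\delta'\}$ for small $\delta'$. In dimension three this determines the oriented diffeomorphism type.

The set $\{\mu=\delta'\}$ is the union of the $n+1$ solid tori $\{|x|=\delta',\ t\le\delta'\}$ in the graphs, and of the piece on which $t=\delta'$. In the coordinates $(z,\zeta)$, this piece is $S^1\times\C P^1$ with tubes about $\zeta=\infty$ and $\zeta=p_j(z)$ removed. The meridians of the solid tori are the curves $x={\rm const}$.

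For $j=0$ the meridian is isotopic to $\zeta={\rm const}$. Filling in this solid torus gives the complement of the closed braid in the boundary of a bidisc, that is, in $S^3$ with its usual orientation. For $j\ge1$, by (\ref{xs}) the meridian is the curve
\[
\zeta=p_j(z)+(1+o(1))\,\eps\lambda_j(z)/x,\qquad|z|=\delta'.
\]
It is a longitude of the $j$-th strand, and its linking number with that strand is the winding number of $\lambda_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $k_1,\dots,k_n$ be the surgery coefficients. Put $\Pi=\prod_{j<k}(p_j-p_k)$ and $W=\Pi\det(\Pi\, G)$. By (\ref{detG}), $W$ is a nonzero homogeneous polynomial on $\C^n$. The braid is a loop in $\{\Pi\ne0\}$, and after a small perturbation it lies in $\{W\ne0\}$. Let $p(z)$ be given by Lemma \ref{loops}, and set
\[
\lambda_j=|\Pi(p(z))|^2z^{k_j}\quad(k_j\ge0),\qquad\lambda_j=|\Pi(p(z))|^2\bar z^{\,|k_j|}\quad(k_j<0).
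\]
With any polynomial $b$ these data are admissible. Propositions \ref{solve} and \ref{link} give the first assertion.

The Borromean rings are the closure of the pure braid $(\sigma_1\sigma_2^{-1})^3$ with three strands, and their complement is hyperbolic. By Thurston's hyperbolic Dehn surgery theorem \cite{Thurston}, surgery with coefficients $(k,k,k)$ gives a hyperbolic manifold for all large $k$. Its first homology group is $(\Z/k)^3$. This gives the second assertion.
\end{proof}

\subsection{The case of several components}

We construct one singularity for each component, and use the translations $b$ to adjust the linking numbers.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $M_1,\dots,M_s$ be the components of $M$. By Proposition \ref{Lick} and the preceding proof, there are data $(p^\alpha,\lambda^\alpha)$ which produce the oriented manifold $M_\alpha$ for every $b$. By Proposition \ref{Haef}, it suffices to make the resulting singularities disjoint, with the linking numbers ${\rm lk}(M_\alpha,M_{\alpha'})$. There is nothing more to prove if $s=1$.

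Choose generic $g_\alpha\in{\rm SU}(3)\subset{\rm Spin}(7)$ and put $e_{\alpha j}=g_\alpha e_j$. Then the linear forms
\[
l_{\alpha j,\alpha'k}(b_1,\dots,b_s)=\det(b_\alpha-b_{\alpha'},e_{\alpha j},e_{\alpha'k})\qquad(\alpha<\alpha')
\]
on $(\C^3)^s$ are nonzero and pairwise non-proportional. Products of small loops around their kernels realize all collections of winding numbers. Applying Lemma \ref{loops} to the product of these forms, we obtain polynomials $b_\alpha(z)$ such that $|l_{\alpha j,\alpha'k}(b(z))|\ge t^{C_3}$ for some $C_3$, and
\begin{align}\label{wind}
\sum_{j,k}\bigl(\mbox{winding number of }l_{\alpha j,\alpha'k}(b(z))\bigr)={\rm lk}(M_\alpha,M_{\alpha'}).
\end{align}

Consider the smooth 4-manifolds $Y_{\alpha j}=\{(z,\eps b_\alpha(z)+xe_{\alpha j});\ z,x\in\C\}$ and the cycles $Y_\alpha=\sum_jY_{\alpha j}$. The intersection number of $Y_{\alpha j}$ and $Y_{\alpha'k}$ at $0$ is the local degree of
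\begin{align}\label{diff}
(z,x,x')\mapsto\eps(b_\alpha-b_{\alpha'})+xe_{\alpha j}-x'e_{\alpha'k},
\end{align}
which is the winding number of $l_{\alpha j,\alpha'k}(b(z))$. So by (\ref{wind}), $Y_\alpha$ and $Y_{\alpha'}$ have intersection number ${\rm lk}(M_\alpha,M_{\alpha'})$ at $0$. Define open subsets of the punctured ball by
\[
O_\alpha=\Bigl\{(z,w);\ {\rm dist}\Bigl(w-\eps b_\alpha(z),\ \bigcup_j\C e_{\alpha j}\Bigr)<r^{C_3+1}\rho\Bigr\}.
\]
They are pairwise disjoint near $0$. Indeed, at a common point of $O_\alpha$ and $O_{\alpha'}$, one of the expressions (\ref{diff}) would have norm less than $2r^{C_3+1}\rho$, with $|w-\eps b_\alpha-xe_{\alpha j}|<r\rho$. As $e_{\alpha j}$ and $e_{\alpha'k}$ are independent, this gives $|x|\lesssim\eps+r\rho$, hence $\rho\lesssim\eps$ and $r\lesssim t$. Taking the determinant with $e_{\alpha j}$ and $e_{\alpha'k}$ then gives $\eps t^{C_3}\lesssim\eps t^{C_3+1}$, which is impossible for small $t>0$.

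Now replace $(p^\alpha,\lambda^\alpha)$ by $(t^{2\nu}p^\alpha,t^{4\nu}\lambda^\alpha)$ for a large integer $\nu$. This preserves admissibility and the framed braid, and it shrinks the curve about the point $b$ by the factor $t^{2\nu}$. Apply Proposition \ref{solve} to these data with $b=g_\alpha^{-1}b_\alpha$, using one large $K$ for all $\alpha$, and rotate the result by $g_\alpha$. We obtain an approximate solution $N_{0,\alpha}$ and an isolated Cayley singularity $N_\alpha$ whose link is diffeomorphic to $M_\alpha$.

Apply part 1 of Lemma \ref{geom} to the curves before shrinking. It shows that, for large $\nu$, outside the tube
\[
T_\alpha=\{|w-\eps b_\alpha(z)|<t^{C_3+2}\eps\}
\]
the manifold $N_{0,\alpha}$ is a union of graphs over the $Y_{\alpha j}$, of height $\lesssim t^{C_3+3}\eps+r^{K-1}\rho$. The tube $T'_\alpha$ of three times this radius lies in $O_\alpha$. By (\ref{vest}), for large $K$ the straight homotopy from $N_{0,\alpha}$ to $N_\alpha$ also lies in $O_\alpha$. In particular the $N_\alpha$ are pairwise disjoint.

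Fix a small closed ball $B$ about $0$, and let $\delta'$ be much smaller than its radius. The link $N_\alpha\cap\partial B$ is homologous in $O_\alpha\cap B$ to the cycle $\{\mu=\delta'\}\subset N_{0,\alpha}$. Push the graphs onto the $Y_{\alpha j}$ outside $T'_\alpha$, which can be done within $O_\alpha$. The resulting cycle differs from the boundary of a neighborhood of $0$ in $Y_\alpha$ by a 3-cycle in $T'_\alpha\cap\{t=\delta'\}$. This set is the product of a circle and a 6-ball, so the difference bounds in it.

Therefore $N_\alpha\cap\partial B$ bounds a 4-chain in $(O_\alpha\cap B)\cup\{0\}$ which agrees with $Y_\alpha$ near $0$. Two of these chains meet only at $0$. So the links of $N_\alpha$ and $N_{\alpha'}$ have linking number ${\rm lk}(M_\alpha,M_{\alpha'})$, and $N=\bigcup_\alpha N_\alpha$ has the required link. It is calibrated by $\Phi_0$, and hence area-minimizing.
\end{proof}

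\section*{Appendix}
\appendix

\section{Proof of Proposition \ref{inv4}}

We split $f$ according to its frequency in $z'$. The low frequencies are treated slice by slice with Proposition \ref{inv2}. The high frequencies are treated by finite propagation speed, as in \cite{CGT}. Assume $\|f\|=1$. In this proof $C_1$ denotes exponents which are independent of $m$.

Multiply the fundamental solution ${\rm const}\cdot|z'|^4\log|z'|$ of $\Delta_+^3$ on $\C$ by a cutoff function. This gives a bounded function $\Theta$ and a smooth function $S$, both supported in the unit disc, with $\Delta_+^3\Theta=\delta_0-S$. Put $\Theta_\ell=\ell^4\Theta(\cdot/\ell)$ and $S_\ell=\ell^{-2}S(\cdot/\ell)$. Taking convolutions in $z'$, we have
\[
f=f_1+f_2,\qquad f_1=S_\ell*f,\qquad f_2=\Delta_+^3g,\qquad g=\Theta_\ell*f .
\]
These fields are supported in $\{|z'|\le\ell+1,\ |w|\le t^{-a}\}$. We have $\|f_2\|\lesssim1$ and $|g|\lesssim\ell^4$, and hence
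\begin{align}\label{gL2}
\|g\|_{L^2}\lesssim t^{-C_1}\ell^5 .
\end{align}

\subsection{Low frequencies}

On each slice $\{z'\}\times\Sigma_z$ we have $\|\nabla_{z'}^kf_1\|\lesssim\ell^{-2-k}$. Let $v^0$ be the solution of $Av^0=f_1$ given on each slice by Proposition \ref{inv2}. The solution operator does not depend on $z'$, so
\[
\jw|\nabla^k_{z'}v^0|_w+\jw^2|d_{\Sigma_z}\nabla_{z'}^kv^0|_w\lesssim t^{-C_1}\ell^{-2-k}\qquad(k\le2).
\]
Put $v_1=\chi(|w|/\ell)v^0$. The cutoff equals 1 on the support of $f_1$. Thus $Dv_1=f_1+g_1$ with
\[
g_1=\chi(|w|/\ell)(\partial_1+i\partial_2)v^0+[A,\chi(|w|/\ell)]v^0 .
\]
Each term gains a factor $\ell^{-1}$, and $\jw\lesssim\ell$ on the support. This proves assertion 1, and assertion 3 for $v_1$.

\subsection{High frequencies}

The manifolds $\Sigma_z$ and $X_z$ are complete. By \cite{Chernoff}, the symmetric Dirac type operators $A$ and $\left(\begin{smallmatrix}0&D^*\\D&0\end{smallmatrix}\right)$ and their powers are essentially self-adjoint, and their wave equations have propagation speed one. Let $H=DD^*=\Delta_++A^2$. The Fourier transform in $z'$ shows that $\Delta_+$ and $A^2$ are commuting nonnegative self-adjoint operators.

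Choose an even Schwartz function $\vartheta$ with $\vartheta(0)=1$ whose Fourier transform is supported in $[-1,1]$. Put $\phi(s)=(1-\vartheta(\ell^3s))/s^2$. By the Paley--Wiener theorem, the Fourier transform of $\phi$ is supported in $[-\ell^3,\ell^3]$. Define
\[
v_2=D^*\phi(\sqrt H)f_2,\qquad g_2=-\vartheta(\ell^3\sqrt H)f_2 .
\]
Then $Dv_2=f_2+g_2$. Both functions of $\sqrt H$ are superpositions of the operators $\cos(s\sqrt H)$ with $|s|\le\ell^3$. So $v_2$ and $g_2$ are supported within distance $\ell^3$ of the support of $f_2$, as required.

Since $f_2=\Delta_+^3g$ and $0\le\Delta_+\le H$, the spectral theorem and (\ref{gL2}) give, for every $k\ge0$,
\[
\|H^kg_2\|_{L^2}\le\sup_{s\ge0}s^{2k+6}|\vartheta(\ell^3s)|\ \|g\|_{L^2}\lesssim t^{-C_1}\ell^{-13}.
\]
By part 3 of Lemma \ref{geom}, $X_z$ is a holomorphic graph of small gradient on every ball of radius $t^{C_1}$. Interior elliptic estimates on these balls bound the $C^1$ norm of $g_2$ by $t^{-C_1}\ell^{-13}$. As $\jw^{1/2}\lesssim\ell^{3/2}$ on the support, assertion 2 follows.

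Finally, $\|v_2\|_{L^2}\le\sup_s|s\phi(s)|\,\|f_2\|_{L^2}\lesssim t^{-C}$. Schauder estimates for $Dv_2=f_2+g_2$ on the same balls give assertion 3 for $v_2$. The field $v=v_1+v_2$ has all the stated properties. \qed

\end{document}
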